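\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}
\newtheorem{corollary}[Theorem]{Corollary}
\newtheorem{proposition}[Theorem]{Proposition}
\newtheorem{lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[Theorem]{Definition}
\newtheorem{remark}[Theorem]{Remark}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\HH}{\mathrm{H}}

\begin{document}
\title[Rank three bundles on fourfolds]{Rank three bundles on fourfolds in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct vector bundles of rank three on smooth projective fourfolds over an algebraically closed field of characteristic $p>0$, by gluing local thickenings of a surface inside a Frobenius neighborhood. We deduce: (1) every triple of integers divisible by $2p^8(p^2-1)^2$ is the triple of Chern classes of a rank three bundle on $\PP^4$, and (2) every local complete intersection curve on a smooth projective fourfold is set-theoretically the zero locus of a section of a rank three bundle. The first result solves Schwarzenberger's existence problem on a subgroup of finite index in $\ZZ^3$. The second extends Ferrand's theorem on space curves to codimension three.
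\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Which sequences of integers $c_1,\dots,c_r$ are the Chern classes of an algebraic vector bundle of rank $r$ on $\PP^n$? This question goes back to Schwarzenberger, who observed that the Riemann--Roch theorem imposes congruences on the $c_i$ (see \cite{Hartshorne} and \cite[Chapter I.6]{OSS}). The hard part is to construct bundles once the congruences hold.

The answer is classical for $n\leq 3$. Schwarzenberger treated the plane \cite{Schwarzenberger}. On $\PP^3$ his congruences are sufficient, by work of Horrocks \cite{Horrocks} and Atiyah--Rees \cite{AtiyahRees} in rank two and of Vogelaar \cite{Vogelaar} in rank three. Rank two bundles on a threefold are plentiful because Serre's construction produces them from curves. Indeed, Ferrand showed that \emph{every} local complete intersection curve in $\PP^3$ is set-theoretically the zero locus of a section of a rank two bundle \cite{Ferrand}.

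On a fourfold, the bundles whose sections vanish on curves have rank three, and Serre's construction does not apply in codimension three. What is known on $\PP^4$ comes from special constructions, notably:
\begin{enumerate}
\item Tango's bundles \cite{Tango}, their weighted versions (Cascini \cite{Cascini}), and the equivariant bundles of Boralevi, Faenzi and Lella \cite{BFL};
\item Sasakura's bundle \cite{ADS}, and the rank three bundles of Mohan Kumar, Peterson and Rao \cite{KPR};
\item sums of a line bundle and a rank two bundle, such as the Horrocks--Mumford bundle or, in positive characteristic, the bundles of Mohan Kumar \cite{Kumar}.
\end{enumerate}
As far as we know, there is no field over which the Chern classes of rank three bundles on $\PP^4$ had been shown to form a subset of positive density in $\ZZ^3$. We prove that in positive characteristic they contain a subgroup of finite index.

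\begin{Theorem}\label{chern}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $c_1,c_2,c_3$ be integers divisible by $M=2p^8(p^2-1)^2$. Then there is a vector bundle of rank three on $\PP^4_k$ with Chern classes $c_1,c_2,c_3$.
\end{Theorem}

In particular, these Chern classes satisfy no nontrivial weighted homogeneous inequality, and every cubic number field is generated by a Chern root of such a bundle. Whenever $z^3+c_1z^2+c_2z+c_3$ is irreducible, the bundle is indecomposable.

The bundles come from a construction that works on any fourfold. It also gives the analogue of Ferrand's theorem:

\begin{Theorem}\label{curves}
Let $X$ be a smooth projective fourfold over an algebraically closed field of characteristic $p>0$.
\begin{enumerate}
\item Let $C\subset X$ be a local complete intersection curve, not necessarily reduced or connected. Then there is a vector bundle of rank three on $X$ with a section whose zero scheme has the same support as $C$. The cycle of this zero scheme is $2p^5(p^2-1)[C]$.
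\item Every nonempty finite set of closed points of $X$ is set-theoretically the zero locus of a section of a vector bundle of rank four.
\end{enumerate}
\end{Theorem}

Some thickening is unavoidable. For example, the disjoint union of a line and a conic in $\PP^4$ is not the zero scheme of a section of a rank three bundle, because its canonical bundle does not extend to $\PP^4$.

The strategy is as follows. After doubling the curve, we make it a Cartier divisor on a complete intersection surface $S$, in such a way that its line bundle $\Lambda$ is generated by two twisted sections. We then thicken $S$ to a local complete intersection $Z$ whose dualizing sheaf is, up to a twist, a positive power of $\Lambda$. The two sections now generate this dualizing sheaf, so they define a rank three bundle. The thickening is given by local equations, which we glue using the Frobenius pullback of $\Lambda$. For Theorem \ref{chern} we apply this to a surface lying on a cone. Matching the Chern classes then becomes a problem about pairs of roots of a cubic congruence.

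We stress two limitations. Theorem \ref{chern} does not say that Schwarzenberger's congruences are sufficient, since our divisibility hypothesis is stronger. Also, we prove nothing in characteristic zero (see Remark \ref{limits}).

\section{Chern Classes and Zero Loci}

\subsection{Schwarzenberger's Question}
Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and
\[q=p^3,\qquad \nu=q(p^2-1),\qquad M=2p^2\nu^2.\]
Curves and surfaces are projective schemes of pure dimension one and two; they may be nonreduced. We abbreviate local complete intersection to lci. If $Z$ is an lci subscheme of a smooth variety, we write $I_Z$ for its ideal, $N_Z=(I_Z/I_Z^2)^\vee$ for its normal bundle, and $[Z]$ for its fundamental cycle. Chern classes on projective space are identified with integers.

\begin{definition}
The \emph{Chern polynomial} of a rank three bundle $E$ on $\PP^4$ is
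\[P_E(z)=z^3+c_1(E)z^2+c_2(E)z+c_3(E).\]
\end{definition}

By the splitting principle, $P_{E(r)}(z)=P_E(z+r)$. The problem of the introduction therefore reads as follows.

\medskip
\noindent\textbf{Question.} Which monic cubics in $\ZZ[z]$ are Chern polynomials of rank three bundles on $\PP^4$?

\subsection{Vector Bundles from Surfaces}
We use the higher rank form of Serre's construction, due to Vogelaar \cite{Vogelaar}. We include the proof because we need to identify a zero scheme.

\begin{lemma}\label{serre}
Let $Z$ be an lci subscheme of codimension two in a smooth variety $X$. Let $M_1,\dots,M_r$ be line bundles on $X$ with $\HH^2(X,M_i)=0$, and let $\eta_i\in\HH^0(Z,\det N_Z\otimes M_i)$ be sections with no common zero. Then there is an exact sequence
\[0\to M_1\oplus\dots\oplus M_r\to F\to I_Z\to 0\]
with $F$ locally free. The zero scheme of $M_r\to F$ is the subscheme of $Z$ cut out by $\eta_1,\dots,\eta_{r-1}$.
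\end{lemma}

\begin{proof}
We have $\mathcal{H}om(I_Z,M_i)=M_i$ and $\mathcal{E}xt^1(I_Z,M_i)=\det N_Z\otimes M_i$. The local-to-global spectral sequence gives an exact sequence
\[\mathrm{Ext}^1(I_Z,M_i)\to\HH^0(Z,\det N_Z\otimes M_i)\to\HH^2(X,M_i)=0.\]
Lift each $\eta_i$, and let $F$ be the resulting extension. Away from $Z$ it is locally split, so there $F$ is locally free and $M_r$ is a subbundle.

Near a point of $Z$, write $I_Z=(f,g)$, trivialize the $M_i$, and lift the $\eta_i$ to functions. The Koszul resolution of $I_Z$ presents $F$ as the quotient of $\OO^{\oplus(r+2)}$ by the vector $(g,-f,\eta_1,\dots,\eta_r)$, up to signs. This vector is unimodular, so $F$ is locally free. After any base change, the last basis vector is a multiple of it exactly when $f,g,\eta_1,\dots,\eta_{r-1}$ all vanish. This identifies the zero scheme.
\end{proof}

\subsection{Double Curves}
The next lemma is Ferrand's doubling construction \cite{Ferrand}.

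\begin{lemma}\label{ferrand}
Let $C$ be an lci curve with ideal $I$ in a smooth projective variety. Let $I/I^2\to\mathcal{L}$ be a surjection onto a line bundle on $C$ with $\HH^1(C,\mathcal{L})=0$. Then the kernel $I'$ of $I\to\mathcal{L}$ defines an lci curve $C'$ with $[C']=2[C]$. Up to isomorphism, $\det N_{C'}$ is the only line bundle on $C'$ whose restriction to $C$ is $\det N_C\otimes\mathcal{L}^{-1}$.
\end{lemma}

\begin{proof}
Locally $I=(f_1,\dots,f_c)$ and $I'=(f_1^2,f_2,\dots,f_c)$ for a regular sequence $f_1,\dots,f_c$. This proves the first claim. It also shows that
\[0\to\mathcal{L}^{2}\to I'/II'\to I'/I^2\to0,\qquad 0\to I'/I^2\to I/I^2\to\mathcal{L}\to0\]
are exact sequences of vector bundles on $C$. Taking determinants gives $\det N_{C'}|_C\cong\det N_C\otimes\mathcal{L}^{-1}$. Finally, $C'$ is a square-zero extension of $C$ by $\mathcal{L}$, so the kernel of $\mathrm{Pic}(C')\to\mathrm{Pic}(C)$ is a quotient of $\HH^1(C,\mathcal{L})=0$.
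\end{proof}

\section{Curves on Fourfolds are Zero Loci}

In this section $X$ is a smooth projective fourfold over $k$ with a very ample line bundle $\OO(1)$.

\subsection{Thickening a surface}
Fix $d_1,d_2>0$ and sections $x\in\HH^0(X,\OO(d_1))$, $y\in\HH^0(X,\OO(d_2))$ which cut out a surface. Set
\[S=V(x,y)\quad\subset\quad W=V(x^q,y^q).\]

\begin{lemma}\label{thicken}
Let $L$ be a globally generated line bundle on $W$. Then there is an lci surface $Z\subset X$ with $S\subset Z\subset W$ such that
\[[Z]=p^2[S]\qquad\text{and}\qquad\det N_Z\cong L^{1-p^2}(d_1+d_2)|_Z.\]
\end{lemma}

\begin{proof}
Choose general sections
\[a\in\HH^0(W,L(d_1)),\quad b\in\HH^0(W,L(d_2)),\quad u\in\HH^0(W,L^{p+1}(d_1+d_2)).\]
These three line bundles are globally generated and $\dim W=2$. Hence $a,b,u$ have no common zero, and $a$ is a unit at each generic point of $W$.

Near a point of $S$, trivialize $\OO(1)$ and $L$, and lift $a,b,u$ to functions on $X$. Put
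\[\ell=ay-bx,\qquad s_1=ux^p-a^p\ell,\qquad s_2=uy^p-b^p\ell,\]
and
\[J=(s_1,\ s_2,\ \ell^p,\ x^{p^2},\ y^{p^2}).\]
Since $q\geq2p^2$, we have $I_W\subset J^2\subset J\subset I_S$. In characteristic $p$ the following identities hold:
\begin{equation}\label{identities}
\begin{aligned}
u\ell^p&=a^ps_2-b^ps_1, &\qquad \ell^{p^2}&=a^{p^2}y^{p^2}-b^{p^2}x^{p^2},\\
s_1^p&=u^px^{p^2}-a^{p^2}\ell^p, & s_2^p&=u^py^{p^2}-b^{p^2}\ell^p.
\end{aligned}
\end{equation}
They show that $J$ equals
\[(s_1,s_2),\qquad(s_1,x^{p^2}),\qquad(s_2,y^{p^2})\]
on the open sets where $u$, $a$, $b$, respectively, is a unit. For instance, suppose $a$ is a unit. Then the formula for $s_1^p$ puts $\ell^p$ in $(s_1,x^{p^2})$, and the first row of \eqref{identities} does the same for $s_2$ and $y^{p^2}$. Thus $J$ is an lci ideal of height two.

On the same three open sets, the invertible $\OO/J$-module $\bigwedge^2(J/J^2)$ is generated by
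\begin{equation}\label{theta}
\frac{s_1\wedge s_2}{u^{p+1}},\qquad\frac{s_1\wedge x^{p^2}}{a^{p^2+p}},\qquad\frac{s_2\wedge y^{p^2}}{b^{p^2+p}}.
\end{equation}
We claim that these agree on overlaps. The elements $s_1^p$, $s_2^p$ and $\ell^{p^2}$ lie in $J^2$. So where $a$ is a unit, \eqref{identities} gives
\[s_2\equiv\frac{b^p}{a^p}\,s_1+\frac{u^{p+1}}{a^{p^2+p}}\,x^{p^2},\qquad y^{p^2}\equiv\frac{b^{p^2}}{a^{p^2}}\,x^{p^2}\pmod{J^2}.\]
Hence the second expression in \eqref{theta} agrees with the other two. Where $b$ is a unit, we have
\[s_1\equiv\frac{a^p}{b^p}\,s_2-\frac{u^{p+1}}{b^{p^2+p}}\,y^{p^2}\pmod{J^2},\]
so the first agrees with the third. Call the resulting generator $\theta$.

It remains to glue. Changing the lifts of $a,b,u$ changes $s_1,s_2,\ell^p$ by elements of $I_W\subset(x^{p^2},y^{p^2})^2$, so it changes neither $J$ nor $\theta$. Changing the trivializations has the effect
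\[(x,y,a,b,u)\mapsto(\alpha x,\ \beta y,\ \lambda\alpha a,\ \lambda\beta b,\ \lambda^{p+1}\alpha\beta u)\]
for units $\alpha,\beta,\lambda$ that are (lifts of) transition functions of $\OO(d_1)$, $\OO(d_2)$ and $L$. This multiplies $\ell$, $s_1$, $s_2$ by $\lambda\alpha\beta$, $\lambda^{p+1}\alpha^{p+1}\beta$, $\lambda^{p+1}\alpha\beta^{p+1}$, respectively. Thus $J$ is preserved and $\theta$ is multiplied by $\lambda^{1-p^2}\alpha\beta$. The ideals $J$ therefore define an lci surface $Z$, and the generators $\theta$ trivialize $\det N_Z^\vee\otimes L^{1-p^2}(d_1+d_2)$.

Finally, let $R$ be the local ring of $X$ at a generic point of $S$. There $a$ is a unit, so $J=(s_1,x^{p^2})$ and $(s_1,x)=(x,y)$. As $x$ is a nonzerodivisor on $R/(s_1)$, the length of $R/J$ is $p^2$ times that of $R/(x,y)$.
\end{proof}

\begin{remark}
If $X=\PP^4$ and $L=\OO_W(t)$, then $Z$ is subcanonical and gives a rank two bundle. The use of $p$th powers to construct rank two bundles on $\PP^4$ is due to Mohan Kumar \cite{Kumar}; see also \cite{KPR}. What matters for us is that $L$ need only be defined on $W$.
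\end{remark}

\subsection{Passing from the surface to the fourfold}
A line bundle on $S$ need not extend to $W$, but it is well known that its $q$th power does. Indeed, $W$ is the preimage of $S$ under the absolute $q$-Frobenius of $X$, which therefore induces a morphism of schemes $\phi:W\to S$. It is the identity on points, and for a line bundle $\Lambda$ on $S$ we have
\[(\phi^*\Lambda)|_S\cong\Lambda^q,\qquad\phi^*\OO_S(1)\cong\OO_W(q).\]

\begin{proposition}\label{transfer}
Let $\Lambda$ be a line bundle on $S$, and let $\sigma_i\in\HH^0(S,\Lambda(j_i))$, $1\leq i\leq r$, be sections with no common zero. Suppose that $\Lambda^{-1}(g)$ is globally generated. Let $t\geq qg$ be an integer, set
\[m=(p^2-1)t-d_1-d_2,\]
and assume that $\HH^2(X,\OO(m+\nu j_i))=0$ for all $i$. Then there are an lci surface $Z$ with $[Z]=p^2[S]$ and a vector bundle $F$ of rank $r+1$ fitting into an exact sequence
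\[0\to\bigoplus_{i=1}^r\OO(m+\nu j_i)\to F\to I_Z\to0.\]
The zero scheme $Y$ of $\OO(m+\nu j_r)\to F$ has support $\{\sigma_1=\dots=\sigma_{r-1}=0\}$. If $r=2$ and $\sigma_1$ defines an effective Cartier divisor $D\subset S$, then $[Y]=p^2\nu[D]$.
\end{proposition}

\begin{proof}
The line bundle
\[L=(\phi^*\Lambda^{-1})(t)=\phi^*(\Lambda^{-1}(g))\otimes\OO_W(t-qg)\]
is globally generated. Lemma \ref{thicken} gives a surface $Z$ with
\[\det N_Z\otimes\OO(m+\nu j_i)\cong\big(\phi^*(\Lambda(j_i))\big)^{p^2-1}\big|_Z.\]
The section $\eta_i=(\phi^*\sigma_i)^{p^2-1}|_Z$ of this line bundle has the same zero set as $\sigma_i$. Applying Lemma \ref{serre} to the $\eta_i$ proves everything except the formula for $[Y]$.

For that, lift a local equation of $D$ to a function $h$ on $X$. Then $Y$ is cut out on $Z$ by $h^\nu$. This is a nonzerodivisor, since $Z$ is Cohen--Macaulay and $Y$ has dimension one. The cycle of an effective Cartier divisor on a pure-dimensional scheme is its intersection with the fundamental cycle \cite[Lemma 1.7.2]{Fulton}. Applying this to $Z$ and to $S$, and using $[Z]=p^2[S]$, we obtain $[Y]=p^2\nu[D]$.
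\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{curves}}]
We treat both parts together. In (1), let $T$ be the empty set. In (2), let $T$ be the given finite set and let $C$ be any complete intersection curve containing it. The curve $V(I_C^2)$ is Cohen--Macaulay, because $I_C/I_C^2$ is locally free on $C$. Choosing a nonzerodivisor in its maximal ideal at each point of $T$ gives an effective Cartier divisor on $V(I_C^2)$ with support $T$. Let $\Theta$ be the associated line bundle.

Put $\mathcal{L}=\det N_C\otimes\Theta^{-1}(\kappa)|_C$. Here $\kappa$ is chosen so large that $N_C\otimes\mathcal{L}$ is globally generated, $\HH^1(C,\mathcal{L})=0$, and
\begin{equation}\label{vanishing}
\HH^i(X,\OO(n))=0\quad\text{for all $i>0$ and $n\geq\kappa$.}
\end{equation}
A general section of $N_C\otimes\mathcal{L}$ vanishes nowhere, so it gives a surjection $I_C/I_C^2\to\mathcal{L}$. By Lemma \ref{ferrand} we obtain an lci curve $C'\subset V(I_C^2)$ with $[C']=2[C]$ and $\det N_{C'}\cong\Theta(-\kappa)|_{C'}$.

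Next choose $d>0$ with $I_{C'}(d)$ globally generated, and let $x,y$ be general sections of this sheaf. They cut out a surface $S\supset C'$. The $2\times3$ matrices of rank at most one have codimension two, so $x$ and $y$ are linearly independent in every fiber of $N_{C'}^\vee(d)$. Thus locally they belong to a regular sequence generating $I_{C'}$, and $C'$ is an effective Cartier divisor on $S$.

Let $\Lambda=\OO_S(C')$, with canonical section $\sigma_1$, and let $j=\kappa+2d$. Since $\Lambda|_{C'}\cong\det N_{C'}\otimes\OO(-2d)$, there is an exact sequence
\[0\to\OO_S(j)\to\Lambda(j)\to\Theta|_{C'}\to0.\]
The Koszul resolution of $\OO_S$ and \eqref{vanishing} show that $\HH^1(S,\OO_S(j))=0$. So the canonical section of $\Theta|_{C'}$ lifts to a section $\sigma_2$ of $\Lambda(j)$. The common zero set of $\sigma_1$ and $\sigma_2$ is $T$.

In (1), apply Proposition \ref{transfer} to $\sigma_1,\sigma_2$; its hypotheses hold for $t\gg0$. A twist of $F$ then has a section vanishing on a curve with cycle $p^2\nu[C']=2p^5(p^2-1)[C]$. In (2), choose in addition a section $\sigma_3$ of a high twist of $\Lambda$ which has no zero on $T$, and apply the proposition to $\sigma_1,\sigma_2,\sigma_3$.
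\end{proof}

\section{Sufficiently Divisible Chern Classes Occur on $\PP^4$}

\subsection{Construction}
To prescribe Chern classes we can no longer take $t$ arbitrarily large. Instead we place the surface on a cone. This lets us thicken it along the rulings without changing $\Lambda$ or its sections.

\begin{proposition}\label{cone}
Let $S_0\subset\PP^3$ be a surface of degree $d$, and let $C\subset S_0$ be an effective Cartier divisor of degree $\gamma$. Suppose that $\OO_{S_0}(C)(j)$ has a section with no zero on $C$, and that $\OO_{S_0}(-C)(g)$ is globally generated. Put $A=\nu j$. Then for all integers $G\geq1$ and $t\geq qg$ there is a rank three bundle $E$ on $\PP^4$ with
\begin{align*}
c_1(E)&=d+G-(p^2-1)t-2A,\\
c_2(E)&=p^2dG-Ac_1(E)-A^2,\\
c_3(E)&=p^2\nu G\gamma.
\end{align*}
\end{proposition}

\begin{proof}
Use coordinates $x_0,\dots,x_3,w$ on $\PP^4$, and let $f(x_0,\dots,x_3)$ be the equation of $S_0$. The surface $S=V(f,w^G)$ misses the point $(0:0:0:0:1)$. Projection from this point is a finite flat morphism $\pi:S\to S_0$ of degree $G$ with $\pi^*\OO(1)=\OO(1)$. Thus $D=\pi^{-1}(C)$ is an effective Cartier divisor of degree $G\gamma$.

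Let $\sigma_1$ be the canonical section of $\Lambda=\OO_S(D)$, and let $\sigma_2\in\HH^0(S,\Lambda(j))$ be the pullback of the given section. All line bundles on $\PP^4$ have vanishing $\HH^2$, so Proposition \ref{transfer} applies with $m=(p^2-1)t-d-G$. The bundle $E=F(-m-A)$ fits into an exact sequence
\[0\to\OO(-A)\oplus\OO\to E\to I_Z(-m-A)\to0,\]
where $\deg Z=p^2dG$. Hence $c_1(E)=-m-2A$ and $c_2(E)=\deg Z+A(m+A)$, which are the first two formulas. The section $\OO\to E$ vanishes on a curve with cycle $p^2\nu[D]$, which gives the third.
\end{proof}

\noindent\textbf{Example.} Let $C$ be a line on a smooth quadric $S_0$, so that we may take $j=0$ and $g=1$. For $p=2$, $G=1$ and $t=8$ we get a bundle with Chern polynomial $z^3-21z^2+8z+96$. Its roots lie in the intervals $(-2,-1)$, $(2,3)$ and $(20,21)$, so it is irreducible.

\medskip
For the general case we need more pairs $(S_0,C)$.

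\begin{lemma}\label{spacecurves}
Let $e\geq1$, $\kappa\geq0$ and $d\geq8\sqrt e+4\kappa$ be integers. Then the hypotheses of Proposition \ref{cone} are satisfied by some surface of degree $d$, with
\[\gamma=2e,\qquad j=d+\kappa,\qquad g=d.\]
\end{lemma}

\begin{proof}
Write $e=\sum n_i^2$ as a sum of at most four positive squares, so that $\sum n_i\leq2\sqrt e$. Choose pairwise disjoint complete intersection curves $C_i=V(f_i,g_i)\subset\PP^3$ of type $(n_i,n_i)$. Two general forms $\alpha_i,\beta_i$ of degree $3n_i+\kappa$ define a surjection
\[N_{C_i}^\vee=\OO_{C_i}(-n_i)^{\oplus2}\to\OO_{C_i}(2n_i+\kappa).\]
The target has no $\HH^1$, because $\omega_{C_i}=\OO_{C_i}(2n_i-4)$. By Lemma \ref{ferrand} the corresponding double curve $C_i'$ satisfies $\det N_{C_i'}\cong\OO(-\kappa)$. Its ideal sheaf is generated by the forms
\[f_i^2,\quad f_ig_i,\quad g_i^2,\quad\beta_if_i-\alpha_ig_i,\]
which have degree at most $4n_i+\kappa$.

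Let $C$ be the disjoint union of the $C_i'$. It has degree $2e$, and $I_C$ is the product of the ideals $I_{C_i'}$. As $\sum(4n_i+\kappa)\leq d$, the sheaf $I_C(d)$ is globally generated. A general section of it therefore induces a nowhere vanishing section of the rank two bundle $N_C^\vee(d)$. It defines a surface $S_0$ on which $C$ is an effective Cartier divisor, with $\OO_{S_0}(-C)(d)$ globally generated and $\OO_{S_0}(C)|_C\cong\OO_C(-\kappa-d)$. Since $\HH^1(S_0,\OO_{S_0}(d+\kappa))=0$, a nowhere vanishing section of $\OO_{S_0}(C)(d+\kappa)|_C$ lifts to $S_0$.
\end{proof}

\subsection{Pairs of roots of a cubic congruence}
For a monic cubic $P\in\ZZ[z]$, set
\[Q(r,s)=\frac{P(s)-P(r)}{s-r}\in\ZZ[r,s].\]
If the bundle in Proposition \ref{cone} has Chern polynomial $P(z+r)$, then $G$ divides both $P(r)$ and $Q(r,r+A)$. We must therefore find two roots of $P$ modulo a large integer, with control on their sizes. The Chinese remainder theorem has been used to distribute roots of congruences since Hooley \cite{Hooley}, and Kowalski and Soundararajan \cite{KS} prove general equidistribution theorems of this kind. We only need density, which has a short proof.

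\begin{lemma}\label{roots}
Suppose that $P$ has nonzero discriminant, and let $U\subset\mathbf{R}^2$ be a nonempty open set. Then there are arbitrarily large integers $n$, prime to $M$, for which there exist $r,s\in M\ZZ$ with
\[(r/n,\,s/n)\in U,\qquad n\mid P(r),\qquad n\mid Q(r,s).\]
\end{lemma}

\begin{proof}
Let $K$ be the splitting field of $P$. Call a prime \emph{good} if it splits completely in $K$ and divides neither $M$ nor the discriminant. Modulo a good prime, $P(Mz)$ has three distinct roots.

The set $M^{-1}U$ contains a product of two open intervals of some length $\varepsilon>0$. Choose an integer $h\geq3$ with $2/h<\varepsilon$, and distinct good primes $\ell_1,\dots,\ell_{2h}>h$. For each $i$ let $\rho_i,\rho_i',\rho_i''$ be the roots of $P(Mz)$ modulo $\ell_i$, and choose an integer $b_i$ with
\[1/h\leq b_i/\ell_i\leq2/h.\]
We take $n=\ell_0\ell_1\cdots\ell_{2h}$, where $\ell_0$ is a further good prime such that
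\begin{equation}\label{step}
b_in/\ell_i\equiv\rho_i'-\rho_i\pmod{\ell_i}\qquad(1\leq i\leq2h).
\end{equation}
These conditions prescribe an invertible residue class for $\ell_0$ modulo $\ell_1\cdots\ell_{2h}$. The corresponding cyclotomic field is linearly disjoint from $K$, as no prime ramifies in both. So Chebotarev's theorem provides arbitrarily large choices of $\ell_0$. Let $\rho_0,\rho_0',\rho_0''$ be the roots modulo $\ell_0$.

Choose integers $r_0,s_0$ such that, modulo $\ell_i$, the pair $(r_0,s_0)$ is $(\rho_i,\rho_i'')$ for $0\leq i\leq h$ and $(\rho_i'',\rho_i)$ for $i>h$. For $1\leq v\leq h$ put
\[r_v=r_0+\sum_{i=1}^{v}b_in/\ell_i,\qquad s_v=s_0+\sum_{i=h+1}^{h+v}b_in/\ell_i.\]
By \eqref{step}, every pair $(r_v,s_w)$ with $0\leq v,w\leq h$ reduces to two distinct roots of $P(Mz)$ modulo each prime factor of $n$.

The sequence $r_v/n$ increases in steps smaller than $\varepsilon$, and by at least $1$ in total. The same holds for $s_w/n$. Hence some pair $(r_v/n,s_w/n)$ lies in $M^{-1}U+\ZZ^2$. Adjust $r_v$ and $s_w$ by multiples of $n$ so that it lies in $M^{-1}U$, and set $r=Mr_v$ and $s=Ms_w$. Then $n$ divides $P(r)$ and $P(s)$ and is prime to $s-r$. It therefore divides $Q(r,s)$.
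\end{proof}

\subsection{Matching the Chern classes}

\begin{proof}[\textbf{Proof of Theorem \ref{chern}}]
Let $P(z)=z^3+c_1z^2+c_2z+c_3$. If $P$ has a repeated root, then all its roots are integers and a sum of line bundles will do. Assume from now on that its discriminant is nonzero.

Consider the functions
\[\delta=\frac{\xi^2+\xi\eta+\eta^2}{p^2\nu},\qquad\mu=\frac{\eta-\xi}{\nu}-\delta\]
of $(\xi,\eta)\in\mathbf{R}^2$, and the inequalities
\begin{equation}\label{region}
\xi>0,\qquad\mu>0,\qquad8\sqrt{\xi^3/M}+4\mu<\delta,\qquad\nu\delta<\nu-\xi-2\eta.
\end{equation}
These have a common solution. Indeed, at $(0,p^2)$ we have $\delta=p^2/\nu$ and $\mu=0$, so the last two hold there because $\nu\geq6p^2$. On the line $\xi=0$ we have $\mu=\eta(p^2-\eta)/(p^2\nu)$. Thus all four hold if we take $\eta$ slightly less than $p^2$ and then $\xi>0$ sufficiently small. Let $U$ be an open disc on whose closure \eqref{region} holds.

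Take $n,r,s$ as in Lemma \ref{roots}, and write $(\xi,\eta)=(r/n,s/n)$. Since $M$ divides $r$, $s$ and the $c_i$, it divides $P(r)$ and
\[Q(r,s)=r^2+rs+s^2+c_1(r+s)+c_2.\]
Both numbers are therefore divisible by $Mn=2p^2\nu^2n$. So the following are integers:
\[G=\nu n,\quad e=\frac{P(r)}{Mn},\quad d=\frac{Q(r,s)}{p^2\nu n},\quad j=\frac{s-r}{\nu},\quad\kappa=j-d.\]
Moreover $\nu$ divides each of $d,G,c_1,r,s$, so
\[t=\frac{d+G-c_1-r-2s}{p^2-1}\]
is an integer as well.

Uniformly on $U$, we have
\[e/n^2=\xi^3/M+O(1/n),\quad d/n=\delta+O(1/n),\quad\kappa/n=\mu+O(1/n),\]
\[(p^2-1)t/n=\delta+\nu-\xi-2\eta+O(1/n).\]
Recall that $\nu=q(p^2-1)$. For $n$ large, \eqref{region} thus gives
\[e\geq1,\qquad\kappa\geq0,\qquad d\geq8\sqrt e+4\kappa,\qquad t\geq qd.\]
By Lemma \ref{spacecurves} we may apply Proposition \ref{cone} with $\gamma=2e$, $g=d$ and $A=\nu j=s-r$. The resulting bundle $E$ satisfies
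\begin{align*}
c_1(E)&=(c_1+r+2s)-2(s-r)=c_1+3r,\\
c_2(E)&=Q(r,r+A)-A(c_1+3r)-A^2=P'(r),\\
c_3(E)&=2p^2\nu^2ne=P(r).
\end{align*}
In other words, $P_E(z)=P(z+r)$. Hence $E(-r)$ has Chern classes $c_1,c_2,c_3$.
\end{proof}

\begin{corollary}
Let $X$ be a smooth projective fourfold over $k$ with a very ample divisor class $H$. For all $c_1,c_2,c_3\in M\ZZ$ there is a rank three bundle on $X$ with Chern classes $c_1H$, $c_2H^2$, $c_3H^3$.
\end{corollary}

\begin{proof}
Pull back the bundle of Theorem \ref{chern} along a finite linear projection $X\to\PP^4$.
\end{proof}

\begin{remark}\label{limits}
The characteristic is used twice: in the identities \eqref{identities}, and to extend a power of $\Lambda$ from $S$ to $W$. The construction depends on $p$, so it does not yield bundles in characteristic zero by a limiting argument. The dimension is also used twice. The sections $a,b,u$ must have no common zero on $S$, and $S$ must carry a line bundle that does not come from $X$. The latter is impossible for a complete intersection of dimension at least three in projective space, by the Grothendieck--Lefschetz theorem.
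\end{remark}

\begin{thebibliography}{99}

\bibitem{ADS} H.~Abo, W.~Decker and N.~Sasakura, \emph{An elliptic conic bundle in $\PP^4$ arising from a stable rank-3 vector bundle}, Math. Z. 229 (1998), 725--741.

\bibitem{AtiyahRees} M.~F.~Atiyah and E.~Rees, \emph{Vector bundles on projective 3-space}, Invent. Math. 35 (1976), 131--153.

\bibitem{BFL} A.~Boralevi, D.~Faenzi and P.~Lella, \emph{A construction of equivariant bundles on the space of symmetric forms}, Rev. Mat. Iberoam. 38 (2022), 761--782.

\bibitem{Cascini} P.~Cascini, \emph{Weighted Tango bundles on $\PP^n$ and their moduli spaces}, Forum Math. 13 (2001), 251--260.

\bibitem{Ferrand} D.~Ferrand, \emph{Courbes gauches et fibr\'es de rang 2}, C. R. Acad. Sci. Paris S\'er. A 281 (1975), 345--347.

\bibitem{Fulton} W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem{Hartshorne} R.~Hartshorne, \emph{Algebraic vector bundles on projective spaces: a problem list}, Topology 18 (1979), 117--128.

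\bibitem{Hooley} C.~Hooley, \emph{On the distribution of the roots of polynomial congruences}, Mathematika 11 (1964), 39--49.

\bibitem{Horrocks} G.~Horrocks, \emph{A construction for locally free sheaves}, Topology 7 (1968), 117--120.

\bibitem{KS} E.~Kowalski and K.~Soundararajan, \emph{Equidistribution from the Chinese Remainder Theorem}, Adv. Math. 385 (2021), 107776.

\bibitem{Kumar} N.~Mohan Kumar, \emph{Construction of rank two vector bundles on $\PP^4$ in positive characteristic}, Invent. Math. 130 (1997), 277--286.

\bibitem{KPR} N.~Mohan Kumar, C.~Peterson and A.~P.~Rao, \emph{Construction of low rank vector bundles on $\PP^4$ and $\PP^5$}, J. Algebraic Geom. 11 (2002), 203--217.

\bibitem{OSS} C.~Okonek, M.~Schneider and H.~Spindler, \emph{Vector bundles on complex projective spaces}, Progress in Mathematics 3, Birkh\"auser, 1980.

\bibitem{Schwarzenberger} R.~L.~E.~Schwarzenberger, \emph{Vector bundles on algebraic surfaces}, Proc. London Math. Soc. (3) 11 (1961), 601--622.

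\bibitem{Tango} H.~Tango, \emph{An example of indecomposable vector bundle of rank $n-1$ on $\PP^n$}, J. Math. Kyoto Univ. 16 (1976), 137--141.

\bibitem{Vogelaar} J.~A.~Vogelaar, \emph{Constructing vector bundles from codimension-two subvarieties}, thesis, Leiden, 1978.

\end{thebibliography}

\end{document}
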